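\documentclass[12pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\nA}{\mathbf{A}}
\newcommand{\nP}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\hvol}{\widehat{\operatorname{vol}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\vol}{vol}
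\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Div}{Div}

\title[Adjunction for K-stability]{Adjunction for normalized volumes\\ and K-stability of singular Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be an $n$-dimensional complete intersection of codimension $k$ in an arbitrary klt singularity $(Y,\Delta)$. Under a discrepancy bound depending on a number $0<a\le 1$, we prove that every special degeneration of $X$ extends to $Y$ with controlled weights. It follows that the normalized volume of $X$ is at least $a^n/(k+a)^{n+k}$ times that of $Y$. We deduce a Bertini theorem: K-semistability passes from a log Fano pair, however singular, to its general linear sections of index at most one. We also show that all nodal three-dimensional linear sections of the homogeneous Mukai varieties are K-semistable.
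\end{abstract}

\maketitle

\section{Introduction}
A Fano variety carries a weak K\"ahler--Einstein metric precisely when it is K-polystable \cite{LXZ}, but deciding this for a given variety is hard, above all when the variety is singular. Kim--Park--Won \cite{KPW} did so for the first secant variety of a rational normal curve, using the fact that its automorphism group has only three orbits. An argument of this kind says nothing about a hyperplane section of the same variety, because the symmetry is lost. In this paper, we ask when K-stability is inherited by subvarieties. We answer the question for complete intersections of small index. The ambient space may have arbitrary klt singularities and a boundary, and the subvariety may be singular as well.

\medskip

All varieties are defined over $\C$, and boundaries are effective $\Q$-divisors. Let $(Y,\Delta)$ be a klt pair, and let $f_1,\dots,f_k$ be regular functions on $Y$, or sections of one line bundle. We call their zero scheme $X$ a \emph{klt complete intersection} if it is a normal variety of codimension $k$ and of dimension $n\ge1$, it is not contained in $\Supp\Delta$, and $(X,\Delta_X)$ is klt, where $\Delta_X:=\Delta|_X$. For $b\in\C^k\setminus\{0\}$, put
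$$
Y_b:=\{(f_1,\dots,f_k)\in\C b\}\subseteq Y~~\text{ and }~~\Delta_b:=\Delta|_{Y_b}.
$$
Thus $Y_b$ is cut out by $k-1$ linear combinations of the $f_j$, and $X$ is a Cartier divisor on it. By inversion of adjunction \cite[Theorem 5.50]{KM}, $(Y_b,\Delta_b)$ is klt near $X$. Given a rational number $a>0$, we say that $X$ is \emph{$a$-mild} if, for general $b$, there is a log resolution of $(Y_b,\Delta_b+X)$ over a neighborhood of $X$ on which every exceptional prime divisor $E$ satisfies
\begin{equation}\label{eq:mild}
A_{Y_b,\Delta_b}(E)\ge(1+a)\ord_E X.
\end{equation}
Here $A$ denotes the log discrepancy. For a divisor in a smooth variety without boundary, (\ref{eq:mild}) is the criterion of Musta\c{t}\u{a}--Popa \cite{MP2} for the minimal exponent to be at least $1+a$.

\medskip

Our first result is local. It concerns Li's \emph{normalized volume} \cite{Li}
$$
\hvol(y,Y,\Delta):=\inf_w A_{Y,\Delta}(w)^{\dim Y}\vol(w),
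$$
where $w$ runs over the valuations centered at the closed point $y$.

\begin{theorem}\label{thm:main1}
Let $y\in(Y,\Delta)$ be a klt singularity, and let $X$ be a klt complete intersection through $y$ of dimension $n$ and codimension $k$. If $X$ is $a$-mild for some $0<a\le1$, then
$$
\hvol(y,X,\Delta_X)\ \ge\ \frac{a^n}{(k+a)^{n+k}}\,\hvol(y,Y,\Delta).
$$
\end{theorem}

The constant is attained (Remark \ref{rem:sharp}). The hypothesis holds whenever the $f_j$ are general elements of an ideal whose log canonical threshold is at least $k+a$ (Lemma \ref{lem:general}).

\medskip

Our second result is global. Let $(Y,\Delta)$ be a log Fano pair, and let $H$ be an ample Cartier divisor proportional to $-(K_Y+\Delta)$. We write $\delta$ for the stability threshold. We write $G$ for the identity component of the group of automorphisms of the affine cone over $(Y,H)$ that preserve the grading and a log pluricanonical volume form. This group is a finite cover of $\Aut^0(Y,\Delta)$, and it acts on $H^0(Y,H)$.

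\begin{theorem}\label{thm:main2}
Suppose that $-(K_Y+\Delta)\sim_\Q(k+a)H$ with $0<a\le1$. Let $X$ be an $a$-mild klt complete intersection of dimension $n$, defined by $f_1,\dots,f_k\in H^0(Y,H)$.
\begin{enumerate}
\item If $\delta(X,\Delta_X)\le1$, then
$$
\frac{n+1}{\delta(X,\Delta_X)}+k\ \le\ \frac{n+k+1}{\delta(Y,\Delta)}.
$$
In particular, if $(Y,\Delta)$ is K-semistable (resp.\ K-stable), then so is $(X,\Delta_X)$.
\item If $(Y,\Delta)$ is K-polystable and the $G$-orbit of $f_1\wedge\dots\wedge f_k$ in $\bigwedge^kH^0(Y,H)$ is closed, then $(X,\Delta_X)$ is K-polystable. If the stabilizer is also finite, then $(X,\Delta_X)$ is K-stable.
\end{enumerate}
\end{theorem}

General members of a base point free system are $a$-mild for every $a$. Hence we obtain a Bertini theorem with no restriction on the singularities.

\begin{corollary}\label{cor:bertini}
Let $(Y,\Delta)$ be a K-semistable log Fano pair with $-(K_Y+\Delta)\sim_\Q\iota H$, where $H$ is a base point free Cartier divisor and $1<\iota\le\dim Y$. If $X$ is the intersection of $\lceil\iota\rceil-1$ general members of $|H|$, then $(X,\Delta_X)$ is K-semistable.
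\end{corollary}

Theorem \ref{thm:main2} also applies to special members.

\begin{corollary}\label{cor:nodal}
Let $Y$ be a K-semistable Fano manifold with $-K_Y\sim_\Q(k+a)H$, where $H$ is Cartier and $0<a\le1$. Then every complete intersection of $k$ members of $|H|$ that has dimension at least three and at worst ordinary double points is K-semistable. In particular, this holds for every nodal Fano threefold of genus $7$, $8$, $9$ or $10$ that is a linear section of the homogeneous Mukai variety of that genus \cite{Mukai}, and for every nodal intersection of three quadrics in $\nP^6$.
\end{corollary}

No condition is imposed on the number of nodes or on the class group. For the secant varieties with which we began, we get the following.

\begin{corollary}\label{cor:secant}
Let $\Sigma\subseteq\nP^5$ be the first secant variety of a rational normal quintic $C$. Every hyperplane transversal to $C$ cuts out on $\Sigma$ a K-stable log del Pezzo surface, of degree $2/3$ and with five points of type $\frac13(1,1)$.
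\end{corollary}

Earlier work on subvarieties mostly treats one ambient space at a time. Zhuang \cite{Zhuang} proved K-stability of smooth complete intersections of index one in projective space whose dimension is large compared with the codimension. Abban--Zhuang \cite{AZ1,AZ2} treated smooth hypersurfaces of small index and most smooth prime Fano threefolds. More recently, Campo--DeVleming--Duarte Guerreiro \cite{CDD} settled general Fano complete intersections in projective space (see also \cite{Hu}). Liu--Xu \cite{LiuXu} settled all smooth Fano hypersurfaces of degree $d$ and dimension at most $2d$, which includes the smooth hypersurfaces covered by Theorem \ref{thm:main2}. Singular threefolds have been studied family by family, for instance in \cite{ACD,DK}. We refer to \cite{XZ} for open problems. The closest general statement that we know is due to Zhang--Zhou \cite{ZZ}. They determine the values of $c$ for which $(Y,cX)$ is K-semistable, \emph{assuming} that both the manifold $Y$ and the smooth divisor $X$ are K-semistable. The Abban--Zhuang method runs in the direction opposite to ours, since it deduces stability of a variety from information on its subvarieties.

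\medskip

Both theorems come from the following statement (Theorem \ref{thm:extension}):
\begin{equation}\label{eq:intro}\tag{$\ast$}
\begin{array}{l}
\text{every special valuation $v$ on $X$ extends to a valuation $w$ on $Y$}\\
\text{with $w(f_j)=A(v)/a$ and $\gr_w\sO_Y/(\ini f_1,\dots,\ini f_k)=\gr_v\sO_X$.}
\end{array}
\end{equation}
It is easy to extend $v$ if the $f_j$ are given a very large weight $c$. The degeneration of $Y$ is then a graded deformation of the degeneration of $X$, of the kind studied by Pinkham \cite{Pinkham}. As long as this deformation is trivial, one can lower $c$ by a procedure modelled on Langton's \cite{Langton}. The main point is that the deformation \emph{must} be trivial when $ac>A(v)$. To prove this for $k=1$, we choose local vector fields $\partial/\partial f$ on a resolution of $Y$. Their differences represent the Kodaira--Spencer class. As in Griffiths' reduction of pole order \cite{Griffiths}, the bound (\ref{eq:mild}) makes these differences logarithmic. A local vanishing theorem then shows that their common leading term is a regular vector field on the degeneration, and this field trivializes it.

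\medskip

Some bound on $a$ is necessary, since Theorem \ref{thm:main2} is false for $a=3$ (Remark \ref{rem:necessary}). Our method does not reach complete intersections of large index in projective space, and it does not address the conjecture of \cite{KPW} on higher secant varieties. We expect the bound to be superfluous for a smooth ambient germ. This would give K-semistability of all smooth Fano complete intersections of hypersurfaces of equal degree.

\begin{conjecture}
If $Y$ is smooth at $y$ and $\Delta=0$, then Theorem \ref{thm:main1} holds for every $a>0$.
\end{conjecture}

Section \ref{sec:special} collects what we need on valuations and their degenerations. In Section \ref{sec:volume}, we establish (\ref{eq:intro}) and Theorem \ref{thm:main1}. Theorem \ref{thm:main2} is proved in Section \ref{sec:Kpoly}, and the corollaries in Section \ref{sec:sections}.

\section{Special Valuations}\label{sec:special}
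In this section, we fix notation, quote two known results, and bound the weights of vector fields on a cone. Our conventions for singularities are those of \cite{Kollar,KM}. A \emph{divisorial valuation} is a positive rational multiple of $\ord_F$ for a prime divisor $F$ on some birational model.

\medskip

Let $\sigma$ be a nonzero rational $m$-canonical form on a variety of dimension $N$. Put
$$
A_\sigma(F):=1+\tfrac1m\ord_F\sigma,
$$
and extend this to divisorial valuations by homogeneity. If $\sigma$ generates $\sO_Y(m(K_Y+\Delta))$, then $A_\sigma=A_{Y,\Delta}$. Suppose that rational functions $x_1,\dots,x_N$ have algebraically independent initial forms with respect to a divisorial valuation $w$. Then $d\log x_1\wedge\dots\wedge d\log x_N$ has exactly a simple pole along the corresponding divisor. Hence
\begin{equation}\label{eq:A}
A_\sigma(w)=\frac{w(h)}m+\sum_i w(x_i)~~\text{ for }~~\sigma=h\,(dx_1\wedge\dots\wedge dx_N)^m.
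\end{equation}
The \emph{divergence} of a rational vector field $\zeta$ is defined through the Lie derivative by $L_\zeta\sigma=m\Div(\zeta)\sigma$.

\medskip

Now let $Y$ be affine, and let $\sigma$ generate $\sO_Y(m(K_Y+\Delta))$. Let $w$ be an integer-valued divisorial valuation centered at a closed point, and assume that $\gr_w\sO_Y$ is finitely generated. Its \emph{Rees space}
$$
\cY:=\Spec\bigoplus_{\lambda\in\Z}t^{-\lambda}\{g\in\sO_Y\mid w(g)\ge\lambda\}
$$
is flat over $\nA^1_t$ and maps to $Y$. It equals $Y\times\Gm$ over $t\ne0$, and its central fiber is $Y_0:=\Spec\gr_w\sO_Y$. By (\ref{eq:A}), the relative form $t^{-mA_\sigma(w)}\sigma$ has neither a zero nor a pole along $Y_0$. So its divisor on the smooth locus of $\cY\to\nA^1$ is $-m\overline\Delta$, where $\overline\Delta$ is the closure of $\Delta\times\Gm$. We denote its restriction to $Y_0$ by $\sigma_0$. This form is homogeneous of weight $mA_\sigma(w)$.

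We call $w$ \emph{special} if $Y_0$ is normal and $(Y_0,-\frac1m\operatorname{div}\sigma_0)$ is klt. The valuation of a Koll\'ar component is special \cite[Section 2.4]{LX2}, so we have the following.

\begin{theorem}[{\cite[Theorem 1.3]{LX2}}]\label{thm:LX}
The normalized volume of an $N$-dimensional klt singularity is the infimum of $A(w)^N\vol(w)$ over the special valuations $w$ centered at it.
\end{theorem}

The second result expresses that logarithmic forms do not depend on the choice of a partial compactification.

\begin{theorem}[{see \cite[Theorem 31.1]{MP1}}]\label{thm:vanishing}
Let $D$ be a reduced simple normal crossing divisor on a smooth variety $\cU$. Let $\mu\colon\cW\to\cU$ be a proper morphism that is an isomorphism over $\cU\setminus D$. Assume that $\cW$ is smooth and that $D':=\mu^{-1}(D)_{\mathrm{red}}$ is a simple normal crossing divisor. Then $R^i\mu_*\Omega^p_\cW(\log D')=0$ for all $i>0$ and all $p$.
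\end{theorem}

\begin{lemma}\label{lem:weight}
Let $v$ be a special valuation on a klt singularity $(X,\Delta_X)$, with graded ring $R_0$ and limit form $\sigma_{X,0}$. Suppose that $\theta$ is a nonzero homogeneous derivation of $R_0$ of weight $-e<0$ and that $L_\theta\sigma_{X,0}=0$. Then $e\le A_{X,\Delta_X}(v)$.
\end{lemma}

\begin{proof}
Put $A:=A_{X,\Delta_X}(v)$ and $n:=\dim X$. As $\theta$ lowers weights, it is locally nilpotent. So there is a homogeneous $x\in\Frac R_0$ of weight $e$ such that $\theta x=1$ and $R_0\subseteq K[x]$, where $K:=\Frac(\ker\theta)$. Choose algebraically independent homogeneous elements $x_1,\dots,x_{n-1}\in K$, and write
$$
\sigma_{X,0}=h\,(d\log x_1\wedge\dots\wedge d\log x_{n-1}\wedge dx)^m.
$$
Then $\theta h=0$, so $h\in K$, and $h$ has weight $m(A-e)$. If $n=1$, then $h$ is constant and $A=e$.

Let $n\ge2$. Extend the weight valuation of $K$ to $K(x)$ by $v'(\sum g_jx^j):=\min_jv'(g_j)$. If $g\in R_0$ is homogeneous of weight $\lambda$ and has degree $j$ in $x$, then $v'(g)=\lambda-je$. This is the weight of the nonzero element $\theta^jg\in R_0$, so it is nonnegative. Thus the divisorial valuation $v'$ has a center on $\Spec R_0$. By (\ref{eq:A}), its log discrepancy is $A-e$, which must be positive.
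\end{proof}

\section{Normalized Volumes}\label{sec:volume}
In this section, we prove (\ref{eq:intro}) and Theorem \ref{thm:main1}, whose hypotheses are in force throughout. We shrink $Y$ around $y$ whenever convenient. Put
$$
P:=\sO_{Y,y}~~\text{ and }~~R:=P/(f_1,\dots,f_k).
$$
Since $P$ is Cohen--Macaulay, the $f_j$ form a regular sequence. Fix a generator $\sigma$ of $\sO_Y(m(K_Y+\Delta))$. Its residue $\sigma_X:=\big(\sigma/(df_1\wedge\dots\wedge df_k)^m\big)|_X$ generates $\sO_X(m(K_X+\Delta_X))$.

\medskip

Fix a special valuation $v$ on $(X,\Delta_X)$ centered at $y$, and put $A:=A_{X,\Delta_X}(v)$. Write
$$
R_0:=\gr_vR=\C[Z_1,\dots,Z_M]/(Q_1,\dots,Q_r)~~\text{ and }~~X_0:=\Spec R_0.
$$
Here $Z_i$ is nonzero in $R_0$ and has weight $p_i\in\Z_{>0}$, the polynomial $Q_\nu$ is homogeneous of weight $e_\nu$, and $Z_1,\dots,Z_n$ are algebraically independent in $R_0$. Choose a set $B$ of exponents such that $\{Z^\beta\}_{\beta\in B}$ is a basis of $R_0$.

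A \emph{lifting} is a tuple $z=(z_1,\dots,z_M)$ in $P$ such that $z_i|_X$ has initial form $Z_i$. By Izumi's theorem, the $v$-adic topology of $R$ is that of the maximal ideal. So the $z^\beta$ with $\beta\in B$ form a topological basis of the completion of $R$. As the $f_j$ form a regular sequence, every $g\in P$ has a unique expansion in the completion,
$$
g=\sum_{\beta\in B,\ j\in\Z_{\ge0}^k}g_{\beta,j}\,z^\beta f^j,\qquad g_{\beta,j}\in\C.
$$
For a rational number $c>0$, set
$$
w_{z,c}(g):=\min\{p\cdot\beta+c|j|\ \mid\ g_{\beta,j}\ne0\}.
$$
We call $(z,c)$ \emph{admissible} if $w_{z,c}(Q_\nu(z))\ge e_\nu$ for all $\nu$.

\begin{lemma}\label{lem:admissible}
If $(z,c)$ is admissible, then $w=w_{z,c}$ is a divisorial valuation centered at $y$. Let $s_j$ be the initial form of $f_j$ in $P_0:=\gr_wP$. Then $P_0$ is a finitely generated normal domain, it is free over $\C[s_1,\dots,s_k]$, and $P_0/(s)=R_0$. In particular, $\vol(w)=\vol(v)/c^k$.
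\end{lemma}

\begin{proof}
Let $\cF^\lambda\subseteq P$ be the ideal generated by all monomials in $z$ and $f$ of weight at least $\lambda$. As $z$ and $f$ generate the maximal ideal, the colength of $\cF^\lambda$ grows like $\lambda^{n+k}$. So the finitely generated algebra $\gr_\cF P$ has dimension $n+k$.

The terms with $j=0$ in the expansion of $Q_\nu(z)$ have weight greater than $e_\nu$, because $Q_\nu$ is a relation in $R_0$. By admissibility, the class of $Q_\nu(z)$ in $\gr^{e_\nu}_\cF P$ therefore lies in the ideal $(s)$ generated by the classes of the $f_j$. Hence the associated graded ring of $\gr_\cF P$ along $(s)$ is a quotient of $R_0[s]$. The latter is a domain of dimension $n+k$, so the two rings are equal.

It follows that $\gr_\cF P$ is a domain, and that the classes of the $z^\beta f^j$ with $\beta\in B$ form a basis of it. Thus $\cF$ is the filtration of a valuation, and this valuation is $w$. It is divisorial because it has rational values and $\dim P_0=n+k$. Finally, the quotient of the graded ring $P_0$ by the regular sequence $s$ is normal, so $P_0$ is normal.
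\end{proof}

Next, we take the boundary into account. Define a rational function $h$, depending on $z$, by
$$
\sigma=h\,(dz_1\wedge\dots\wedge dz_n\wedge df_1\wedge\dots\wedge df_k)^m.
$$
It is a unit at the generic point of $X$. For an admissible $(z,c)$, formula (\ref{eq:A}) gives
\begin{equation}\label{eq:crepant}
A_{Y,\Delta}(w_{z,c})-A-kc=\tfrac1m\big(w_{z,c}(h)-v(h|_X)\big).
\end{equation}
We call $(z,c)$ \emph{crepant} if it is admissible and this number is zero.

\begin{lemma}\label{lem:crepant}
Let $(z,c)$ be crepant. Then $\sigma_0$ is regular and nonvanishing at the generic point $\xi$ of $X_0\subseteq Y_0$, and its residue is $\sigma_{X,0}$. For every $b\neq 0$, the pair $(z|_{Y_b},c)$ is crepant for $X\subseteq Y_b$. Its central fiber is $\{s\in\C b\}\subseteq Y_0$, and its limit form is the residue of $\sigma_0$.
\end{lemma}

\begin{proof}
Rescale $w=w_{z,c}$ to be integer-valued. On $\cY$, the functions $t$, $t^{-c}f_j$ and $t^{-p_i}z_i$ for $i\le n$ are \'etale coordinates at $\xi$. So $\tilde h:=t^{-w(h)}h$ has divisor $-m\overline\Delta$ near $\xi$, and $1/\tilde h$ is regular at $\xi$. The restriction of $\tilde h$ to the Rees space of $v$ has order $v(h|_X)-w(h)=0$ along $X_0$. Hence $\tilde h$ is a unit at $\xi$, which is the first assertion.

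Expansions restrict to expansions on $Y_b$. So $(z|_{Y_b},c)$ is admissible, with the stated central fiber. The restriction of $\tilde h$ to its Rees space is still a unit at $\xi$, and the remaining assertions follow.
\end{proof}

We call a crepant pair $(z,c)$ \emph{split} if the initial forms $\ini z_i\in P_0$ satisfy all the relations $Q_\nu$, so that $P_0=R_0[s]$, and if moreover $\ini h\in\Frac R_0$. In other words, $Y_0=X_0\times\nA^k$, and $\sigma_0$ is invariant under translation in $s$. The next proposition is the heart of the paper.

\begin{proposition}\label{prop:divisor}
Suppose that $k=1$. If $(z,c)$ is crepant and $ac>A$, then there is a lifting $z'$ such that $w_{z',c}=w_{z,c}$ and $(z',c)$ is split.
\end{proposition}

\begin{proof}
Write $f=f_1$, $s=s_1$ and $w=w_{z,c}$. It suffices to find a homogeneous derivation $\partial$ of $P_0$ with
\begin{equation}\label{eq:goal}
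\partial s=1~~\text{ and }~~L_\partial\sigma_0=0.
\end{equation}
Indeed, $\partial$ then has negative weight, so it is locally nilpotent. Hence $P_0=(\ker\partial)[s]$, and $\ker\partial$ maps isomorphically onto $R_0$. Choose $z_i'\in P$ whose initial form is the element of $\ker\partial$ lying over $Z_i$. The initial forms of the monomials $z'^\beta f^j$ are again a basis of $P_0$, so $w_{z',c}=w$. The second condition in (\ref{eq:goal}) shows that $(z',c)$ is split.

Multiplying $v$, $w$, $c$ and $A$ by a positive integer, we may assume that $w$ is integer-valued and that $ac-A\ge1$. We regard $s=t^{-c}f$ as a function on $\cY$.

\medskip

\noindent\emph{Step 1: local vector fields.} Let $\pi\colon\widetilde Y\to Y$ be a log resolution satisfying (\ref{eq:mild}), and write $\pi^*X=\widetilde X+\Gamma$ with $\Gamma$ exceptional. Let $E$ be the reduced sum of the exceptional divisors and the components of the strict transform of $\Delta$. On $\widetilde Y$, the divisor of $\sigma$ is supported on $E$, and (\ref{eq:mild}) gives
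\begin{equation}\label{eq:div}
\tfrac1m\operatorname{div}\sigma+E+\widetilde X\ \ge\ \widetilde X+(1+a)\Gamma\ \ge\ \Gamma+a\operatorname{div}f.
\end{equation}
The second inequality uses $a\le1$.

Near each point of $\pi^{-1}(y)$, there is a section $\zeta$ of $T_{\widetilde Y}(-\log E)(\Gamma)$ with $\zeta f=1$. At a point of $\widetilde X$, choose coordinates $x_0,\dots,x_n$ adapted to $E+\widetilde X$ such that $f=x_0g$, with $g$ a monomial in $x_1,\dots,x_n$, and take $\zeta=g^{-1}\partial/\partial x_0$. Any other point lies on a component $\{x_1=0\}$ of $\Gamma$. There $\theta=x_1\partial/\partial x_1$ has the property that $\theta f/f$ is a unit, and we take $\zeta=\theta/\theta f$.

After shrinking $Y$, we obtain an open cover $\{U_i\}$ of $\widetilde Y$ with such fields $\zeta_i$. Let $g$ be a local equation of $\Gamma$. The field $g(\zeta_i-\zeta_j)$ is logarithmic along $E$ and kills $f$, so it is tangent to $\widetilde X$ as well:
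\begin{equation}\label{eq:difference}
g(\zeta_i-\zeta_j)\in T_{\widetilde Y}(-\log(E+\widetilde X))~~\text{ on }U_i\cap U_j.
\end{equation}

\medskip

\noindent\emph{Step 2: the leading term.} Let $U_0$ contain the generic point of the center of $w$ on $\widetilde Y$. View the $\zeta_i$ as rational vector fields on $\cY$ that kill $t$. Let $l$ be the least integer such that $t^{c+l}\zeta_0$ is regular at the generic point of $Y_0$. Since $t^c\zeta_0(s)=1$, we have $l\ge0$. The restriction
$$
\partial:=(t^{c+l}\zeta_0)|_{Y_0}
$$
is a nonzero rational vector field on $Y_0$, homogeneous of weight $-c-l$. We have $\partial s=1$ if $l=0$, and $\partial s=0$ if $l>0$.

Since $g\zeta_0$ is logarithmic along $E$, the function $g\Div(\zeta_0)$ is regular on $U_0$. The first inequality in (\ref{eq:div}) gives
$$
A+c=A_{Y,\Delta}(w)\ge w(\widetilde X)+(1+a)w(\Gamma)=c+a\,w(\Gamma).
$$
So $w(g)\le A/a<c$. Thus $t^{c+l}\Div(\zeta_0)$ vanishes along $Y_0$, that is, $L_\partial\sigma_0=0$.

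\medskip

\noindent\emph{Step 3: the field $\partial$ is regular.} As $Y_0$ is normal, it is enough to check this along each prime divisor $W\subseteq Y_0$. Take an affine neighborhood $\cU\subseteq\cY$ of the generic point of $W$ that is smooth over $\nA^1$ and on which $\omega_\cU(Y_0)$ has a generator $\Theta_0$. Since $W$ has codimension two in $\cY$, we may assume that the rational map $\cU\dashrightarrow\widetilde Y$ is defined outside $W$. Resolve it by a proper morphism $\mu\colon\cW\to\cU$ that is an isomorphism outside $Y_0$, such that $\cW$ is smooth and $D':=\mu^{-1}(Y_0)_{\mathrm{red}}$ has simple normal crossings. Let $\cW_i\subseteq\cW$ be the preimage of $U_i$. Denoting contraction by $\lrcorner$, we claim that
\begin{equation}\label{eq:cocycle}
\omega_{ij}:=t^{c-1}(\zeta_i-\zeta_j)\,\lrcorner\,\Theta_0\ \in\ H^0\big(\cW_i\cap\cW_j,\ \Omega^{n+1}_\cW(\log D')\big).
\end{equation}

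We check this along each prime divisor $F$ of $\cW_i\cap\cW_j$. If $F\not\subseteq D'$, then $F$ is a divisor on $Y\times\Gm$, and its image in $Y$ has codimension at most one. The poles of $\zeta_i$ and $\zeta_j$ are $\pi$-exceptional, so $\omega_{ij}$ is regular along $F$.

Suppose that $F\subseteq D'$. Near the center of $F$ on $\widetilde Y\times\nA^1$, choose a generator $\Theta$ of the sheaf of top forms with logarithmic poles along $E+\widetilde X+\{t=0\}$. Write $\Theta_0=\varphi\Theta$. Then
$$
\omega_{ij}=\frac{t^{c-1}\varphi}{g}\cdot\big(g(\zeta_i-\zeta_j)\,\lrcorner\,\Theta\big).
$$
By (\ref{eq:difference}), the second factor is a logarithmic form on $\widetilde Y\times\nA^1$, so its pullback is logarithmic along $F$. To estimate the first factor, we compute the log discrepancy of $F$ for the $m$-canonical form $\sigma':=\sigma\wedge(dt/t)^m$ on the two models. On $\widetilde Y\times\nA^1$, the bound (\ref{eq:div}) and the equality $f=t^cs$ give
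$$
A_{\sigma'}(F)\ \ge\ A_\Theta(F)+\ord_Fg+a\ord_Ff\ \ge\ A_\Theta(F)+\ord_Fg+ac\ord_Ft.
$$
On $\cU$, since $A_{Y,\Delta}(w)=A+c$ and $\overline\Delta$ is effective, we have
$$
A_{\sigma'}(F)\ \le\ A_{\Theta_0}(F)+(A+c)\ord_Ft.
$$
As $\ord_F\varphi=A_{\Theta_0}(F)-A_\Theta(F)$, we conclude that
$$
\ord_F\big(t^{c-1}\varphi/g\big)\ \ge\ (ac-A-1)\ord_Ft\ \ge\ 0.
$$
This proves (\ref{eq:cocycle}).

The $\omega_{ij}$ form a \v{C}ech cocycle. By Theorem \ref{thm:vanishing} and the affineness of $\cU$, we can write $\omega_{ij}=\omega_i-\omega_j$ with $\omega_i\in H^0(\cW_i,\Omega^{n+1}_\cW(\log D'))$. Define rational vector fields $\eta_i$ by $\omega_i=\eta_i\,\lrcorner\,\Theta_0$. Then
$$
\zeta:=t^{c+l}\zeta_i-t^{l+1}\eta_i
$$
does not depend on $i$. The field $\eta_i$ belongs to $T_\cU(-\log Y_0)$ at every codimension one point of $\cU$ that lies in $\cW_i$. So $\zeta$ is regular along every prime divisor of $\cU$ other than $Y_0$. Taking $i=0$, we see that $\zeta$ is also regular along $Y_0$, is tangent to $Y_0$, and restricts to $\partial$. As $\cU$ is smooth, $\zeta$ is regular on all of $\cU$. Hence $\partial$ is regular along $W$.

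\medskip

\noindent\emph{Step 4: $l=0$.} Otherwise $\partial s=0$. Divide $\partial$ by the largest possible power of $s$, and restrict it to $X_0$. We get a nonzero homogeneous derivation of $R_0$ of weight less than $-c$. By Step 2 and Lemma \ref{lem:crepant}, it preserves $\sigma_{X,0}$. Since $c>A/a\ge A$, this contradicts Lemma \ref{lem:weight}. Therefore $\partial$ satisfies (\ref{eq:goal}).
\end{proof}

\begin{proposition}\label{prop:split}
Proposition \ref{prop:divisor} holds for every $k$. Moreover, the initial forms of the $z_i'$ in $P_0$ are uniquely determined.
\end{proposition}

\begin{proof}
Put $K_0:=\Frac R_0$, and write $\sigma_{X,0}=h_0(Z)(dZ_1\wedge\dots\wedge dZ_n)^m$. Here $h_0$ is a quotient of two polynomials in $Z_1,\dots,Z_M$ that are nonzero in $R_0$. For homogeneous elements $x_i\in P_0$ lying over the $Z_i$, set
$$
\rho(x):=h_0(x)(dx_1\wedge\dots\wedge dx_n\wedge ds_1\wedge\dots\wedge ds_k)^m/\sigma_0
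$$
and $\Phi(x):=(Q_1(x),\dots,Q_r(x),\rho(x)-1)$. By Lemma \ref{lem:crepant}, the entries of $\Phi(x)$ lie in the maximal ideal $(s)$ of the regular local ring $\sO_{Y_0,\xi}$. As at the start of the previous proof, it suffices to show that $\Phi(x)=0$ has exactly one solution.

We first linearize $\Phi$. For $j\ge1$, let $N_j$ be the space of tuples $\phi=(\phi_i)$ with $\phi_i\in R_0$ homogeneous of weight $p_i-jc$. Define a $\C$-linear map $\Lambda\colon N_j\to K_0^{r+1}$ by
$$
\Lambda(\phi):=\Big(\ \Big(\sum_i\phi_i\frac{\partial Q_\nu}{\partial Z_i}\Big)_{\nu},\ \ \frac1{h_0}\sum_i\phi_i\frac{\partial h_0}{\partial Z_i}+m\sum_{i\le n}D_i\phi_i\ \Big),
$$
where $D_1,\dots,D_n$ are the derivations of $K_0$ dual to $dZ_1,\dots,dZ_n$. Changing $x$ by $s^\alpha\phi$ modulo $(s)^{j+1}$, where $|\alpha|=j$, changes $\Phi(x)$ by $s^\alpha\Lambda(\phi)$ modulo $(s)^{j+1}$. An element of $\ker\Lambda$ is a derivation of $R_0$ of weight $-jc<-A$ that preserves $\sigma_{X,0}$. So $\Lambda$ is injective by Lemma \ref{lem:weight}. Uniqueness follows by looking at the lowest order in $s$ at which two solutions differ.

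For existence, let $b$ be general, and write $s=ub$ on the subvariety $\{s\in\C b\}$ of $Y_0$. By Lemma \ref{lem:crepant} and Proposition \ref{prop:divisor}, the equation $\Phi=0$ has a solution $x^b$ on this subvariety. We construct, by induction on $j\ge1$, a tuple $x$ in $P_0$ such that $x\equiv x^b$ modulo $u^j$ for general $b$. For $j=1$, any $x$ will do. Given such an $x$, write
$$
x^b\equiv x+u^j\phi(b)\pmod{u^{j+1}},\qquad\phi(b)\in N_j.
$$
On $\{s\in\C b\}$, we then have $\Phi(x)\equiv-u^j\Lambda(\phi(b))$ modulo $u^{j+1}$. Since $b$ is general, the entries of $\Phi(x)$ lie in $(s)^j$, and $-\Lambda(\phi(b))$ is the value at $b$ of their part of degree $j$. As $\Lambda$ is injective, $\phi(b)$ is given by a homogeneous polynomial of degree $j$ in $b$ with coefficients in $N_j$. Lift these coefficients homogeneously to $P_0$, and replace $x$ by $x+\phi(s)$. This completes the induction.

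Once $jc>\max p_i$, we have $x=x^b$ on $\{s\in\C b\}$ for general $b$, for reasons of weight. These subvarieties are dense in $Y_0$, so $\Phi(x)=0$.
\end{proof}

We can now prove the precise form of (\ref{eq:intro}).

\begin{theorem}\label{thm:extension}
There is a lifting $z$ such that $(z,A/a)$ is crepant. Suppose in addition that $(Y,\Delta)$ is an affine cone with vertex $y$, that the $f_j$ are homogeneous of the same degree, and that $v$ is $\Gm$-invariant. Then $z$ can be chosen homogeneous, so that $w_{z,A/a}$ is $\Gm$-invariant.
\end{theorem}

\begin{proof}
For any lifting $z$, write $h=h_1/h_2$ with $h_1,h_2\in P$ not vanishing on $X$. If $c$ exceeds all the $e_\nu$ and both numbers $v(h_i|_X)$, then $(z,c)$ is crepant. We lower $c$ in finitely many steps.

Suppose that $(z,c)$ is crepant and $c>A/a$. By Proposition \ref{prop:split}, we may assume that it is split. For each nonzero $g\in P$, the function $\gamma\mapsto w_{z,\gamma}(g)$ is the minimum of finitely many rational affine functions on $[A/a,c]$. For $\gamma$ slightly less than $c$,
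$$
w_{z,\gamma}(g)=w_{z,c}(g)-(c-\gamma)\deg_s(\ini g).
$$
Splitness means that $w_{z,c}(Q_\nu(z))>e_\nu$, and it implies that $\ini h_1$ and $\ini h_2$ have the same degree in $s$. By (\ref{eq:crepant}), $(z,\gamma)$ is therefore crepant for all rational $\gamma$ slightly less than $c$.

Let $[c',c]$ be the largest subinterval of $[A/a,c]$ on which $(z,\gamma)$ remains crepant. Then $c'<c$ is rational, and $(z,c')$ is crepant by continuity. If $c'=A/a$, we are done. Otherwise $(z,c')$ is not split, as the previous paragraph would enlarge the interval. By Proposition \ref{prop:split}, some $Z_i$ then has two different homogeneous lifts to $\gr_{w_{z,c'}}P$. Hence $p_i-jc'\in\Z_{\ge0}$ for some $i$ and some $j\ge1$. Only finitely many numbers $c'>A/a$ have this property, so repeating the procedure leads to $A/a$.

In the conical case, choose $\sigma$, the $Z_i$ and the first lifting homogeneous for the grading of the cone. At each step $\Gm$ acts on $P_0$. By the uniqueness in Proposition \ref{prop:split}, the initial forms of the $z_i'$ are eigenvectors. So the $z_i'$ can again be chosen homogeneous.
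\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
Let $v$ be a special valuation on $(X,\Delta_X)$ centered at $y$, and let $w=w_{z,A/a}$ be given by Theorem \ref{thm:extension}. Then $A_{Y,\Delta}(w)=(k+a)A/a$, and $\vol(w)=(a/A)^k\vol(v)$ by Lemma \ref{lem:admissible}. Thus
$$
\hvol(y,Y,\Delta)\le A_{Y,\Delta}(w)^{n+k}\vol(w)=\frac{(k+a)^{n+k}}{a^n}\,A^n\vol(v).
$$
Now apply Theorem \ref{thm:LX}.
\end{proof}

\begin{remark}\label{rem:sharp}
Equality holds in Theorem \ref{thm:main1} for the cones over the pairs in Theorem \ref{thm:main2} whenever $(Y,\Delta)$ is K-semistable. For instance, a general hyperplane section of the three-dimensional ordinary double point is $1$-mild, and the two normalized volumes are $2$ and $16$.
\end{remark}

\section{K-polystability}\label{sec:Kpoly}
In this section, we prove Theorem \ref{thm:main2} by applying Theorem \ref{thm:extension} to cones. Let $(X,\Delta_X)$ be a log Fano pair with $-(K_X+\Delta_X)\sim_\Q aH$. For a divisorial valuation $v$ over $X$, let $S_H(v)$ be the limit, as $l\to\infty$, of the average of $v/l$ over a basis of $H^0(X,lH)$ compatible with $v$. Then
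$$
\delta(X,\Delta_X)=\inf_v\frac{A_{X,\Delta_X}(v)}{a\,S_H(v)}.
$$
A prime divisor over $X$ is called \emph{special} if it induces a special test configuration. We use the following standard facts.

\begin{theorem}[\cite{LX1,BJ,BLZ,LXZ}]\label{thm:criteria}
Let $(X,\Delta_X)$ be a log Fano pair.
\begin{enumerate}
\item It is K-semistable if and only if $\delta\ge1$, and K-stable if and only if $\delta>1$. If $\delta\le1$, then $\delta$ is computed by a special divisor.
\item If it is K-semistable, then it is K-polystable if and only if every special divisor with $A=aS_H$ has central fiber isomorphic to $(X,\Delta_X)$. In that case, every divisorial valuation with $A=aS_H$ is, up to scaling, the weight valuation of a one-parameter subgroup of $\Aut(X,\Delta_X)$.
\end{enumerate}
\end{theorem}

From now on, we are in the situation of Theorem \ref{thm:main2}. We change notation slightly and put
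$$
P:=\bigoplus_{l\ge0}H^0(Y,lH)~~\text{ and }~~R:=P/(f_1,\dots,f_k).
$$
The cone over a log Fano pair is klt \cite[Lemma 3.1]{Kollar}, so $P$ and $R$ are Cohen--Macaulay. As $\dim R\ge2$, it follows that $R=\bigoplus_lH^0(X,lH)$. By adjunction, $-(K_X+\Delta_X)\sim_\Q aH$. So $\Spec R$ is a klt complete intersection in the cone over $(Y,\Delta)$.

\begin{lemma}\label{lem:cone}
The complete intersection $\Spec R\subseteq\Spec P$ is $a$-mild.
\end{lemma}

\begin{proof}
The cone over $(Y_b,\Delta_b)$ is klt at its vertex by inversion of adjunction, so $(Y_b,\Delta_b)$ is klt everywhere. Extend the resolution in (\ref{eq:mild}) to a log resolution $\pi$ of the whole of $(Y_b,\Delta_b+X)$. The new exceptional divisors have $\ord_EX=0$, so (\ref{eq:mild}) still holds. The total space of $\pi^*\sO(-H)$ is a log resolution of the cone over $Y_b$. Its exceptional divisors are the preimages of those of $\pi$, which keep their invariants, and the zero section. The zero section has log discrepancy $1+a$, because $-(K_{Y_b}+\Delta_b)\sim_\Q(1+a)H$, and $\Spec R$ has order one along it.
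\end{proof}

\begin{proposition}\label{prop:global}
Let $F$ be a special divisor over $(X,\Delta_X)$, and put $\theta:=A_{X,\Delta_X}(F)/a$. There is a divisorial valuation $\bar w$ over $Y$ with $\bar w(f_j)=\theta$ for all $j$, such that
$$
A_{Y,\Delta}(\bar w)=(k+a)\theta~~\text{ and }~~(n+k+1)S_H(\bar w)=(n+1)S_H(F)+k\theta.
$$
In the central fiber of $\bar w$, the initial forms of the $f_j$ cut out the central fiber of $F$, together with its boundary.
\end{proposition}

\begin{proof}
Define a $\Gm$-invariant valuation on $R$ by $v(g):=\ord_F(g)+l$ for $g\in R_l$. It is centered at the vertex and has log discrepancy $A_{X,\Delta_X}(F)+a=a(\theta+1)$.

We check that $v$ is special. For sufficiently divisible $e$, the quotient of its Rees space by the group of $e$-th roots of unity is the relative cone over the special test configuration of $F$. This cone, with its boundary and its central fiber, is a plt pair. The quotient map is \'etale in codimension one, because $H$ is Cartier and $\gr_vR$ is nonzero in all large degrees. So the same holds for the Rees space, and its central fiber is normal and klt.

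By Lemma \ref{lem:cone} and Theorem \ref{thm:extension}, $v$ has a $\Gm$-invariant crepant extension $w$ with $w(f_j)=\theta+1$. Put $\bar w(g):=w(g)-l$ for $g\in P_l$. By Lemma \ref{lem:admissible}, there is an isomorphism of bigraded vector spaces
\begin{equation}\label{eq:bigraded}
\gr_{\bar w}P\cong(\gr_FR)[s_1,\dots,s_k],
\end{equation}
where each $s_j$ has degree one and weight $\theta>0$. In particular, the minimum of $\bar w$ on $P_l$ is zero for $l\gg0$. Hence $\bar w$ is the order of vanishing of sections along the restriction of $w$ to $\C(Y)$, which is a nontrivial divisorial valuation. Crepancy gives
$$
A_{Y,\Delta}(\bar w)+(k+a)=A(w)=a(\theta+1)+k(\theta+1),
$$
which is the first formula.

Since $\dim R_i$ grows like $i^n$, the average degree of the factor from $\gr_FR$ in the degree $l$ part of (\ref{eq:bigraded}) is asymptotic to $(n+1)l/(n+k+1)$. The average degree in $s$ is then asymptotic to $kl/(n+k+1)$. This yields the second formula. The last assertion follows from Lemmas \ref{lem:admissible} and \ref{lem:crepant}.
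\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
(1) By Theorem \ref{thm:criteria}, there is a special divisor $F$ with $\delta(X,\Delta_X)=\theta/S_H(F)$. Proposition \ref{prop:global} gives
$$
\frac{n+k+1}{\delta(Y,\Delta)}\ \ge\ \frac{(n+k+1)S_H(\bar w)}{\theta}\ =\ \frac{n+1}{\delta(X,\Delta_X)}+k.
$$
So $\delta(X,\Delta_X)<1$ forces $\delta(Y,\Delta)<1$, and $\delta(X,\Delta_X)=1$ forces $\delta(Y,\Delta)\le1$.

\medskip

(2) By (1), $(X,\Delta_X)$ is K-semistable. Let $F$ be a special divisor with $S_H(F)=\theta$. Then $S_H(\bar w)=\theta$, so $A_{Y,\Delta}(\bar w)=(k+a)S_H(\bar w)$. As $(Y,\Delta)$ is K-polystable, $\bar w$ is the weight valuation of a rational grading of $P$ that is compatible with the degree and preserves $\Delta$. Subtract $\theta$ times the degree from this grading. The log pluricanonical form of the cone then has weight
$$
m\big(A_{Y,\Delta}(\bar w)-(k+a)\theta\big)=0.
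$$
So a multiple of the new grading is a nontrivial one-parameter subgroup $\lambda$ of $G$.

All $\lambda$-weights occurring in $f_j$ are nonnegative, and the component $f_j^0$ of weight zero is the initial form of $f_j$. Thus the nonzero vector $f_1^0\wedge\dots\wedge f_k^0$ lies in the closure of the orbit of $f_1\wedge\dots\wedge f_k$, and hence in the orbit itself. By Proposition \ref{prop:global}, the central fiber of $F$ is therefore isomorphic to $(X,\Delta_X)$. This proves K-polystability. Since $\lambda$ fixes $f_1^0\wedge\dots\wedge f_k^0$, no such $F$ exists when the stabilizer is finite. In that case $\delta(X,\Delta_X)>1$.
\end{proof}

\begin{remark}\label{rem:necessary}
Neither hypothesis of Theorem \ref{thm:main2} can be dropped. The Grassmannian $\operatorname{Gr}(2,5)$ is K-polystable, but its smooth linear sections of codimension two are K-unstable \cite{Fujita}; here $a=3$. The smooth quintic del Pezzo threefold is K-polystable, and its hyperplane sections have $a=1$. A nodal hyperplane section is K-unstable by Liu's volume bound \cite{Liu}, since $5>(3/2)^2\cdot2$. For a node of a surface in a smooth threefold, the blow-up gives (\ref{eq:mild}) only for $a\le1/2$.
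\end{remark}

\section{Linear Sections}\label{sec:sections}
In this section, we verify mildness in the situations of the three corollaries.

\begin{lemma}\label{lem:general}
Let $(Y,\Delta)$ be a klt pair with $\dim Y>k$. Let $V$ be a finite-dimensional space of sections of a line bundle, with base ideal $\mathfrak a$. Assume that $\lct(Y,\Delta;\mathfrak a)\ge k+a$ for some rational $a>0$; this is automatic if $\mathfrak a=\sO_Y$. Then each connected component of the zero scheme $X$ of $k$ general elements of $V$ is an $a$-mild klt complete intersection.
\end{lemma}

\begin{proof}
Take a log resolution $\pi\colon\widetilde Y\to Y$ of $(Y,\Delta,\mathfrak a)$. Let $E_i$ be the components of its simple normal crossing boundary, and put $A_i:=A_{Y,\Delta}(E_i)>0$ and $m_i:=\ord_{E_i}\mathfrak a$. Then $A_i\ge(k+a)m_i$. A general member $D$ pulls back to $\widetilde D+\sum m_iE_i$. By Bertini's theorem, $\widetilde D$ is smooth and transversal to all strata of $\sum E_i$.

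Since $A_i-m_i>0$, the pair $(Y,\Delta+D)$ is plt. So $D$ is normal and $(D,\Delta|_D)$ is klt \cite[Theorem 5.50 and Proposition 5.51]{KM}. If $k=1$, then $\pi$ satisfies (\ref{eq:mild}). If $k>1$, the components of $E_i\cap\widetilde D$ have log discrepancy $A_i-m_i\ge(k-1+a)m_i$, and we repeat the argument on $D$. For general $b$, the variety $Y_b$ is cut out by $k-1$ general elements of $V$, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bertini}]
Put $k:=\lceil\iota\rceil-1$ and $a:=\iota-k\in(0,1]$. Then $X$ has positive dimension, and it is connected because $H$ is ample. Apply Lemma \ref{lem:general} and Theorem \ref{thm:main2}(1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nodal}]
Let $X$ be the complete intersection, and let $n\ge3$ be its dimension. It is normal and klt. At each node, the differential of $(f_1,\dots,f_k)$ has rank $k-1$. A general $b$ lies outside its image, so $Y_b$ is smooth at the nodes. It is smooth at the other points of $X$, and it is smooth away from $X$ by Bertini's theorem. Blowing up the nodes gives a log resolution of $(Y_b,X)$. Each exceptional divisor $E$ has
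$$
A_{Y_b}(E)=n+1\ge4\ge2(1+a)=(1+a)\ord_EX.
$$
So $X$ is $a$-mild, and Theorem \ref{thm:main2}(1) applies.

The Mukai varieties of genus $7$, $8$, $9$ and $10$ are homogeneous, hence K\"ahler--Einstein. Their three-dimensional linear sections have $a=1$ and $k=7$, $5$, $3$ and $2$, respectively. For three quadrics in $\nP^6$, take $H=\sO_{\nP^6}(2)$, $k=3$ and $a=1/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:secant}]
We use the following facts from \cite[Theorem 1.1 and Section 2]{KPW}. The threefold $\Sigma$ is K-polystable, with $\Aut(\Sigma)=\operatorname{PGL}(2,\C)$, $-K_\Sigma\sim_\Q\frac43H$ and $H^3=6$. It has a resolution $\nP(\mathcal E)\to\Sigma$, where $\mathcal E$ is the bundle on $\nP^2=\operatorname{Sym}^2\nP^1$ whose fiber at a divisor $q$ is $H^0(\sO_{\nP^1}(5)|_q)$. The exceptional divisor is $Z=\nP^1\times\nP^1$, and it maps to $C$ by a projection.

A hyperplane transversal to $C$ is given by a binary quintic $f$ with distinct roots. The corresponding section of $\mathcal E$ vanishes exactly at the ten pairs of distinct roots. Near such a pair it is $(f(x_1),f(x_2))$, so these zeros are reduced. Hence the preimage $\widetilde X$ of the hyperplane section $X$ is the blow-up of $\nP^2$ at ten points. It meets $Z$ transversally in five disjoint curves. Each of them is the strict transform of a line through four of the points, so it has self-intersection $-3$.

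Thus $(\Sigma,X)$ is plt, and $X$ is a normal surface with five points of type $\frac13(1,1)$ and $K_X^2=H^3/9=2/3$. As $\ord_ZX=0$, it is $\frac13$-mild. Finally, $G=\operatorname{SL}(2,\C)$, and a binary quintic with distinct roots has a closed orbit and a finite stabilizer. So $X$ is K-stable by Theorem \ref{thm:main2}(2).
\end{proof}

\end{document}
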